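\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\def\Z{\mathbb{Z}}
\def\Prob{\mathbb{P}}
\def\eps{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\newcommand{\parag}[1]{\medbreak\par\noindent{\bf\em#1}}

\title{Polygons and Polyominoes by Area: Power-Law Bounds on their Number and their Diameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The numbers of polyominoes and of self-avoiding polygons of area~$n$ are believed to grow like $\mu^nn^\beta$ with $\beta=-1$, and a typical one is believed to have diameter $n^\nu$ with $\nu\approx0.64$. We prove power-law bounds on both quantities for the unrestricted models. A uniformly random polyomino or polygon has diameter at most $n^{13/14}\log^2n$ with overwhelming probability, and the same holds for polycubes and lattice trees in every dimension. The counts satisfy two-sided estimates at every scale, which confine the exponent, if it exists, to $-13/7\le\beta\le-7/13$. The upper estimate improves the bound $-1/2$ obtained by Madras in 1995. The lower one shows that the generating function of rooted polyominoes is infinite at its critical point, which excludes mean-field behaviour. The main tool is a weighting of the vertices of a tree that detects where a long path has been cut.
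\end{abstract}

\maketitle

\section{\bf Introduction}

No formula is known for the number of \emph{polyominoes} with $n$ cells, nor for the number of \emph{self-avoiding polygons} of area~$n$ on the square lattice. In either family, the number $a_n$ of objects and the diameter of a typical object $A$ are conjectured to satisfy
\begin{equation}\label{conj}
a_n\sim C\cdot\mu^n\cdot n^{\beta},\qquad \diam A\approx n^{\nu}.
\end{equation}
Series analysis gives $\mu\approx4.0626$ for polyominoes and $\mu\approx3.9709$ for polygons~\cite{JeGu00}. The two exponents should be universal, with
\[
\beta=-1,\qquad \nu\approx0.641;
\]
see~\cite{HsNaGr05,JeGu00,PaSo81}. These are the exponents of planar \emph{branched polymers}, whose other standard model is the lattice tree.

The value $\beta=-1$ comes from the dimensional reduction of Parisi and Sourlas~\cite{PaSo81}. Brydges and Imbrie~\cite{BrIm03} proved it for polymers made of touching discs, by an identity that depends on rotation invariance. On the lattice, Hara and Slade~\cite{HaSl92} obtained the mean-field values $\beta=-5/2$ and $\nu=1/4$ for trees in sufficiently high dimension. In the plane, Madras~\cite{Madras95} proved $a_n=O(\mu^nn^{-1/2})$, and the known lower bound is $\mu^nn^{-O(\log n)}$~\cite{Bui22,Rensburg92}. As for the diameter, we know of no earlier power improvement on the trivial upper bound $n$ in low dimension. For self-avoiding walks the same question has received much attention: see Duminil-Copin and Hammond~\cite{DuHa13}, the quantitative results of~\cite{ArPaPiPo26}, and the recent preprint~\cite{OpenAI26} on the honeycomb lattice.

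Much of the combinatorial work on~\eqref{conj} concerns solvable subclasses. In one of them, the 3-sided prudent polygons, Beaton, Flajolet and Guttmann~\cite{BeFlGu11} found that counting by area produces a transcendental exponent and an oscillating amplitude. They warned that other models might hide similar features. One therefore wants estimates that apply to the full models and presuppose no asymptotic form.

This article gives such estimates. Expressed through the exponents of~\eqref{conj}, they read
\begin{equation}\label{main}
\nu\le\frac{13}{14},\qquad\qquad -\frac{13}{7}\le\beta\le-\frac{7}{13}.
\end{equation}
Three points deserve mention: $(i)$~the bound on the diameter holds for every large~$n$, in every dimension $d\ge2$, with a stretched exponential tail; $(ii)$~Madras's exponent is improved, on average over~$n$, by the factor $14/13$ in every dimension; $(iii)$~in the plane, $\sum na_n\mu^{-n}$ diverges, whereas it converges in mean-field theory. The conjecture $\beta=-1$ itself is not proved here.

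\parag{Plan and results of the paper.}
Section~\ref{surg-sec} defines the models and develops two operations on them. Joining (Subsection~\ref{join-subsec}) is a version of Madras's construction. Cutting (Subsection~\ref{cut-subsec}) is the new ingredient: Proposition~\ref{cut-prop} shows that a long path can be cut in many places at which the two loose ends remain easy to find. Section~\ref{asy-sec} sets the two operations against each other. It contains the precise forms of~\eqref{main}, namely Theorem~\ref{diam-thm} for the diameter and Theorem~\ref{count-thm} for the counts. Section~\ref{conclu-sec} summarizes what is proved and what remains open.

\section{\bf Joining and cutting animals}\label{surg-sec}

Our arguments apply to three families at once. We first equip their members with a common tree structure, and then count the ways to assemble two of them and to take one apart.

\subsection{Main definitions and results.}\label{def-subsec}
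Let $d\ge2$. The points of $\Z^d$ are called \emph{cells}. When $d=2$, we also view them as closed unit squares.

\begin{definition}
A \emph{polyomino} (a \emph{polycube} if $d\ge3$) is a finite connected induced subgraph of~$\Z^d$. A \emph{polygon} is a planar polyomino whose cells form a closed topological disc. A \emph{lattice tree} is a finite connected subgraph of $\Z^d$ without cycles.
\end{definition}

Polygons in this sense are the interiors of self-avoiding polygons. Fix one of the three families and call its members \emph{animals}. The size $|A|$ is the number of cells of~$A$. Animals are counted up to translation, $a_n$ is the number of those of size~$n$, and $\Prob_n$ is the uniform distribution on them.

Two animals can be concatenated by placing the lexicographically first cell of one next to the lexicographically last cell of the other. This classical argument~\cite{Klarner67} shows that the growth constant $\mu=\lim a_n^{1/n}$ exists, and that the normalized counts $u_n:=a_n\mu^{-n}$ satisfy
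\begin{equation}\label{super}
u_{m+n}\ge u_mu_n,\qquad 0<u_n\le1,\qquad u_n^{1/n}\to1.
\end{equation}
We put $u_0=1$ and
\[
\rho:=\frac{d-1}{d}.
\]
The letters $c,C$ denote positive constants that depend only on the family, the dimension and, where one is present, the parameter~$\eps$. The earlier bounds for branched polymers on $\Z^d$ that are closest to ours are the following.
\begin{equation}\label{known-tab}
\hbox{\small
\begin{tabular}{lll}
\hline\hline
\em Quantity & \em Bound & \em References\\
\hline
number, from above & $u_n\le Cn^{-\rho}$ & Madras~\cite{Madras95}\\
number, from below & $u_n\ge n^{-C\log n}$ & Janse van Rensburg~\cite{Rensburg92}, Bui~\cite{Bui22}\\
exponent, from below (trees) & $\beta\ge-5/2$ & Bovier, Fr\"ohlich and Glaus~\cite{BoFrGl86}\\
diameter & $1/d\le\nu\le1$ & trivial\\
\hline\hline
\end{tabular}}
\end{equation}

\parag{Geometry.}
The \emph{diameter} $\diam A$ is taken in the maximum norm. Let $p_i(A)$ be the number of lattice lines parallel to the $i$th axis that meet~$A$, and let $p(A)=\max_ip_i(A)$. Connectivity and the Loomis--Whitney inequality~\cite{LoWh49} give
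\begin{equation}\label{proj}
p(A)\ge\diam A,\qquad p(A)\ge|A|^{\rho}.
\end{equation}

\parag{Skeletons.}
Order the edges of $\Z^d$ first by direction, with the horizontal ones (parallel to the first axis) coming first, and then lexicographically by position. The \emph{skeleton} of $A$ is its minimal spanning tree for this order. This construction commutes with translations. We write $\ell(A)$ for the number of edges in a longest path of the skeleton. Deleting some edges from the skeleton leaves a forest; the subgraphs of $A$ induced on its components are called \emph{pieces}.

\begin{lemma}\label{piece-lem}
Every piece is an animal, and its skeleton is the corresponding subtree of the skeleton of~$A$.
\end{lemma}

\begin{proof}
A spanning tree is minimal exactly when each edge outside it exceeds all the edges of the tree path joining its endpoints. This property passes to a subtree and the subgraph induced on it.

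Pieces of polyominoes are polyominoes, and pieces of trees are trees. For polygons, consider the \emph{row graph} of a planar polyomino. Its vertices are the maximal horizontal runs of cells, and two runs are adjacent when they meet as closed sets. Runs are convex and no three of them meet, so the polyomino is homotopy equivalent to its row graph. Hence the row graph of a polygon is a tree. Conversely, if the row graph of a polyomino is a tree, then connectivity forces each of its edges to be a contact along a segment. The polyomino is then a disc.

Each run of a polygon $A$ is a path of the skeleton, so a piece meets it in an interval or not at all. The row graph of a piece is therefore a connected subgraph of the row graph of~$A$, hence a tree.
\end{proof}

An animal is determined by its pieces, their relative positions and the deleted edges. For polyominoes and polygons, the pieces and their relative positions already determine both the animal and the deleted edges.

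\parag{Centroids and cores.}
The \emph{centroid} of an animal of size $n$ is a cell whose removal from the skeleton leaves components of size at most~$n/2$; a tie is broken lexicographically. For $\eta>0$, the \emph{$\eta$-core} is the set of skeleton edges whose deletion leaves two pieces of size at least~$\eta n$. We use two facts about it.
\begin{itemize}
\item[$(\bf C_1)$] If $n\ge2$ and $\eta\le1/(4d)$, the $\eta$-core is non-empty. Indeed, the largest branch at the centroid has between $(n-1)/(2d)$ and $n/2$ cells.
\item[$(\bf C_2)$] An $\eta$-core with $r$ edges contains a path with at least $\eta r$ edges. Indeed, the core is a tree, and its leaves carry disjoint pieces of size at least~$\eta n$. It thus has at most $1/\eta$ leaves and is covered by that many paths.
\end{itemize}

\subsection{Joining two animals.}\label{join-subsec}
Following Madras~\cite{Madras95}, we slide one animal towards the other. We stop a little before they touch, so that the junction is a single edge and no hole is created.

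\begin{lemma}\label{join-lem}
Let $A,B$ be animals, and choose one of the $p_i(A)$ lines parallel to the $i$th axis that meet~$A$. To these data one can associate an animal $J$ of size $|A|+|B|+11$ that contains translates of $A$ and~$B$, together with a marked skeleton edge whose deletion leaves pieces of sizes $|A|+6$ and $|B|+5$. Each marked animal arises at most $C$ times.
\end{lemma}

\begin{proof}
Put the lexicographically first cell of $B$ far away on the chosen line. Move $B$ along the line by unit steps until its $\ell^1$ distance to $A$ first equals~$12$. Take a lattice path $c_0,c_1,\ldots,c_{12}$ from $A$ to~$B$, and let $J$ be the union of $A$, $B$ and this path (with all induced edges, except in the case of trees).

The cell $c_j$ is at distance exactly $j$ from $A$ and $12-j$ from~$B$. Hence $c_6c_7$ is the only edge of $J$ that leaves $A\cup\{c_1,\ldots,c_6\}$. It belongs to every spanning tree, and we mark it. Given $J$ and the marked edge, there are boundedly many possibilities for the path and the axis. These determine $A$, $B$ and the line.

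It remains to ensure that $J$ is a polygon when $A$ and $B$ are. Up to symmetry, $c_{12}-c_0=(x,y)$ with $x\ge6$ and $y\ge0$. Choose the path made of three east steps, $y$ north steps and $x-3$ east steps.

The three cells that touch the east side of $c_1$ are within distance~$1$ of~$c_2$, so they are not in~$A$. Thus $c_1$ meets $A$ along one arc, made of its west side and possibly its north and south sides. In the same way, $c_2$ meets $A\cup c_1$ exactly along its west side. Each of $c_3,\ldots,c_6$ is disjoint from $A$ and meets the preceding cells along one side. Since gluing two discs along a boundary arc gives a disc, $A\cup c_1\cup\cdots\cup c_6$ is a disc. By symmetry, so is $B\cup c_{11}\cup\cdots\cup c_7$. These two discs meet exactly along the common side of $c_6$ and~$c_7$.
\end{proof}

Madras's doubling argument now yields his bound in a weighted form.

\begin{prop}\label{madras-prop}
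For all $n\ge1$, one has $\sum_{|A|=n}p(A)\le C\mu^n$.
\end{prop}

\begin{proof}
Fix an axis $i$ and set $X_n=\mu^{-n}\sum_{|A|=n}p_i(A)$. Apply Lemma~\ref{join-lem} with $|A|=|B|=n$. We have $p_i(J)\ge p_i(B)$, and a tree with $2n+11$ vertices has at most two edges that cut off $n+5$ of them. Therefore $X_{2n+11}\ge cX_n^2$. If $cX_n>1$ for some~$n$, iteration produces exponential growth along a subsequence. This is impossible, since $X_n\le n$. Summing over $i$ completes the proof.
\end{proof}

\subsection{Cutting a long path.}\label{cut-subsec}
To undo a cut, one must say at which cell of each piece it was made. This could cost a factor equal to the size of each piece. However, if the cut lies on a path that carries little mass per edge, each piece ends in a thin tip, and a tree has few such tips. The following weight makes this idea quantitative.

\begin{definition}
Root the skeleton of an animal $P$ at its centroid. Let $s(v)$ be the number of descendants of a cell~$v$, counting $v$ itself. If $v_0,\ldots,v_k=a$ is the path from the root to~$a$, the \emph{tip weight} of $a$ is
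\begin{equation}\label{defQ}
Q_P(a):=\prod_{j=1}^k\left(\frac{2}{1+x_j}\right)^{12},\qquad x_j:=\frac{s(v_j)}{s(v_{j-1})}.
\end{equation}
\end{definition}

Every factor in~\eqref{defQ} is at least~$1$. The total weight is nevertheless only polynomial.

\begin{lemma}\label{total-lem}
Every animal $P$ satisfies $\sum_{a\in P}Q_P(a)\le|P|^6$.
\end{lemma}

\begin{proof}
We first show that, for $0<x\le1$,
\begin{equation}\label{psi}
\psi(x):=x^6\left(\frac2{1+x}\right)^{12}\le\frac{x^2}{x^2+(1-x)^2}.
\end{equation}
Put $y=(1-x)/x$ and $t=y^2/(4(1+y))$. Then $\psi(x)=(1+t)^{-6}$, and \eqref{psi} reads $(1+t)^6\ge1+y^2$. The inequality $(y-1)^2\ge0$ is equivalent to $3y\le1+16t$. Consequently
\[
(1+t)^6-1-y^2\ \ge\ t\left(6+15t+20t^2-4(1+y)\right)\ \ge\ \frac t3\left(2-19t+60t^2\right)\ \ge\ 0,
\]
because $19^2<480$. This proves~\eqref{psi}. If positive numbers $x_i$ add up to~$1$, then $(1-x_i)^2\ge\sum_{k\ne i}x_k^2$, and so
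\begin{equation}\label{kraft}
\sum_i\psi(x_i)\le\sum_i\frac{x_i^2}{\sum_kx_k^2}=1.
\end{equation}

We now prove the bound for every rooted tree, by induction on its size~$s$. Let the subtrees at the root have sizes $x_1s,\ldots,x_ks$, and put $x_0=1/s$, so that $\sum_{i\ge0}x_i=1$. The root has weight $1\le s^6\psi(x_0)$. By induction, the $i$th subtree contributes at most
\[
\left(\frac2{1+x_i}\right)^{12}(x_is)^6=s^6\psi(x_i).
\]
The total is at most $s^6$ by~\eqref{kraft}.
\end{proof}

The form of the factors in~\eqref{defQ} is dictated by the next identity. It is a special case of the normalization of Kerov's transition measure for interlacing sequences~\cite{Kerov93}.

\begin{lemma}\label{residue-lem}
Let $t_1<\cdots<t_h$ be real numbers. For $1\le i\le h$ and $1\le j<h$, let $x_{ij}\in[0,1)$ be the distance from $t_i$ to the nearer end of $[t_j,t_{j+1}]$, divided by the distance to its farther end. Then
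\begin{equation}\label{residue}
\sum_{i=1}^h\pi_i=1,\qquad\hbox{where}\quad\pi_i:=\prod_{j=1}^{h-1}\frac{1+x_{ij}}2.
\end{equation}
\end{lemma}

\begin{proof}
The rational function
\[
\prod_{j=1}^{h-1}\Big(z-\frac{t_j+t_{j+1}}2\Big)\Big/\prod_{k=1}^h(z-t_k)
\]
behaves like $1/z$ at infinity, so its residues add up to~$1$. In the residue at~$t_i$, pair the midpoint of each interval with the end of that interval farther from~$t_i$. Each $t_k$ with $k\ne i$ is used once, and the product obtained is~$\pi_i$.
\end{proof}

Let $S$ be a path in the skeleton. Its \emph{body} consists of its interior vertices together with the branches of the skeleton that leave $S$ at those vertices.

\begin{prop}\label{cut-prop}
Let $A$ be an animal of size $n\ge2$, and let $S$ be a path of $r\ge1$ edges in its skeleton. There are weights $w(e)\ge0$ on the edges of $S$ such that
\begin{equation}\label{gain}
\sum_{e\in S}w(e)\ge c\left(\frac r{\log n}\right)^{13},
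\end{equation}
and such that the following holds. Delete an edge $e=aa'$ of~$S$, together with any set of skeleton edges outside $S$ that have no endpoint in its body. Then the pieces $P\ni a$ and $P'\ni a'$ satisfy
\begin{equation}\label{QQ}
Q_P(a)\,Q_{P'}(a')\ge w(e).
\end{equation}
\end{prop}

\begin{proof}
For $r\le3$, take $w=1$. Otherwise, list the edges of $S$ in order as $e_1,\ldots,e_r$. Let $t_i$ be the size of the piece that contains the initial vertex of $S$ when $e_i$ alone is deleted. Thus $t_1<\cdots<t_r$, and for $j<i$ exactly $t_i-t_j$ cells lie between $e_j$ and~$e_i$.

\smallskip
\emph{Choice of a window.} Classify the indices $1<i<r$ according to which of $t_1,t_r$ is nearer to~$t_i$, and according to the dyadic interval $[2^k,2^{k+1})$ that contains this smaller distance. There are $O(\log n)$ classes, each made of consecutive indices. One of them, say $I=\{f,\ldots,g\}$, has $|I|\ge cr/\log n$. By construction,
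\begin{equation}\label{buffer}
t_g-t_f<\min(t_f-t_1,\ t_r-t_g).
\end{equation}
Define $x_{ij}$ and $\pi_i$ by applying Lemma~\ref{residue-lem} to $t_f,\ldots,t_g$, with these indices. Put $w(e_i)=(4\pi_i)^{-12}$ for $i\in I$, and $w(e_i)=0$ otherwise. By~\eqref{residue} and convexity, $\sum_{i\in I}\pi_i^{-12}\ge|I|^{13}$. This gives~\eqref{gain}.

\smallskip
\emph{The two tips.} Let $e_i=aa'$ with $i\in I$, where $a$ is on the initial side. By Lemma~\ref{piece-lem}, the tip weights of $P$ and $P'$ can be read from the skeleton of~$A$. The piece $P$ contains all cells between $e_1$ and~$e_i$, so \eqref{buffer} gives
\[
|P|\ge t_i-t_1>2(t_i-t_f).
\]
If $i>f$, the cells between $e_f$ and $e_i$ thus form a branch of $P$ with fewer than half of its cells. This branch cannot contain the centroid. The path from the centroid to $a$ therefore ends with $e_f,\ldots,e_{i-1}$, and the cell reached after $e_j$ has $t_i-t_j$ descendants. For $f\le j\le i-2$, the step along $e_{j+1}$ has ratio
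\[
\frac{t_i-t_{j+1}}{t_i-t_j}=x_{ij}.
\]
The same reasoning in $P'$ produces steps with ratios $x_{ij}$ for $i+1\le j\le g-1$.

We have now met every interval $[t_j,t_{j+1}]$ of the window, except the at most two that end at~$t_i$. Each of those contributes a factor $1/2$ to~$\pi_i$. Discarding all the other factors of~\eqref{defQ}, which are at least~$1$, we obtain
\[
Q_P(a)\,Q_{P'}(a')\ \ge\prod_{\substack{f\le j<g\\ j\ne i-1,\,i}}\left(\frac2{1+x_{ij}}\right)^{12}\ge\ (4\pi_i)^{-12}.\qedhere
\]
\end{proof}

\section{\bf Asymptotics}\label{asy-sec}

Here is the principle, with logarithms ignored. Cut a stretched animal into pieces of size $m$ and diameter~$R$. Each cut gains a factor $R^{13}$ by Proposition~\ref{cut-prop}. Locating the two ends of a piece costs $m^{12}$ by Lemma~\ref{total-lem}, and recording its size costs~$m$. Proposition~\ref{madras-prop} gains one more factor~$R$. The balance per piece is $m^{13}/R^{14}$, so stretched animals are rare as soon as $R\gg m^{13/14}$.

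\begin{theorem}\label{diam-thm}
Consider polygons, or polyominoes or lattice trees in any dimension $d\ge2$. For all $n\ge2$ and all $D\ge n^{13/14}\log^2n$,
\begin{equation}\label{tail}
\Prob_n(\diam A\ge D)\le C\exp\left(-\frac{c\,D^{14}}{(n\log n)^{13}}\right).
\end{equation}
Moreover, for every $\eps>0$ and all large~$n$,
\begin{equation}\label{tail2}
\Prob_n\left(\ell(A)\ge n^{1-\rho/13+\eps}\right)\le\exp(-n^{\eps}).
\end{equation}
\end{theorem}

At $D=n^{13/14}\log^2n$, the right-hand side of~\eqref{tail} is already $C\exp(-c\log^{15}n)$. In the plane, \eqref{tail2} shows that even the distances measured inside a typical animal are at most $n^{25/26+\eps}$.

\begin{theorem}\label{count-thm}
Let $\eps>0$.

$(i)$ For each family of Theorem~\ref{diam-thm} and all $m\ge1$,
\begin{equation}\label{upper}
\sum_{m\le n\le2m}a_n\mu^{-n}\le C\,m^{1-14\rho/13+\eps}.
\end{equation}

$(ii)$ For polygons and planar polyominoes, there is a $\delta>0$ such that, for all large~$m$,
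\begin{equation}\label{lower}
\sum_{\delta m\le n\le m}a_n\mu^{-n}\ge m^{-6/7-\eps}.
\end{equation}
For polycubes in $\Z^3$, the same holds with $4/3$ in place of $6/7$.
\end{theorem}

For polygons and planar polyominoes, it follows that the counts $na_n$ of rooted objects satisfy
\begin{equation}\label{rooted}
m^{1/7-o(1)}\le\sum_{n\le m}na_n\mu^{-n}\le m^{19/13+o(1)}.
\end{equation}
By Markov's inequality, \eqref{upper} also gives $a_n\le\mu^nn^{-7/13+\eps}$ for all $n$ outside a set of density zero. If $a_n=\mu^nn^{\beta+o(1)}$, then $\beta$ lies in the range stated in~\eqref{main}.

We first establish a criterion for lower bounds. We then prove Theorem~\ref{diam-thm}, and finally the two parts of Theorem~\ref{count-thm}.

\subsection{A criterion for lower bounds.}
If every animal splits cheaply into two pieces of comparable size, the normalized counts cannot be small throughout an entire scale.

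\begin{lemma}\label{crit-lem}
Let $\gamma\ge0$ and $0<\delta<1/2$. Suppose that, for all large~$n$,
\begin{equation}\label{split}
u_n\le n^\gamma\sum_{\delta n\le j\le(1-\delta)n}u_ju_{n-j}.
\end{equation}
Then $\sum_{\delta m\le n\le m}u_n\ge\frac14\delta^{2\gamma}m^{-\gamma}$ for all large~$m$.
\end{lemma}

\begin{proof}
Put $v_n=(n/\delta^2)^\gamma u_n$. Since $j(n-j)\ge\delta^2n^2$ in the sum, \eqref{split} implies $v_n\le\sum_jv_jv_{n-j}$, over the same range of~$j$. Take $m$ so large that this holds for all $n>m$, and suppose that the conclusion fails at~$m$. Then $\sum_{\delta m\le n\le m}v_n<1/4$. Hence, for some $z>1$, the sums
\[
V_N:=\sum_{\delta m\le n\le N}v_nz^n
\]
satisfy $V_m\le1/4$. For $N\ge m$ we have $V_{N+1}\le1/4+V_N^2$, so $V_N\le1/2$ by induction. This makes $u_n$ decay exponentially, contrary to~\eqref{super}.
\end{proof}

As a first application, we recover the known quasi-polynomial bound~\cite{Bui22,Rensburg92} for all our families. By $(\bf C_1)$, every animal of size $n\ge2$ can be cut into two pieces of size at least $n/(4d)$. Two given pieces can be linked by an edge in at most $2dn^2$ ways. So \eqref{split} holds with $\gamma=3$ and $\delta=1/(4d)$.

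For each large~$m$, Lemma~\ref{crit-lem} then provides $j\in[\delta m,m]$ with $u_j\ge m^{-5}$, whence $u_m\ge m^{-5}u_{m-j}$. After $O(\log m)$ repetitions the index is bounded. Therefore
\begin{equation}\label{quasi}
u_n\ge\exp(-C\log^2n),\qquad n\ge2.
\end{equation}

\subsection{The diameter.}

\begin{proof}[Proof (Theorem~\ref{diam-thm})]
We may assume that $n$ is large. Let $K,R\ge1$ be integers, and let $\mathcal E$ be a set of animals of size~$n$. Suppose that in each of them we have chosen an oriented skeleton path, divided into consecutive subpaths $S_1,\ldots,S_{2K+1}$ of at least $R$ edges each.

Delete one edge $e_k=b_kb_k'$ from each $S_{2k}$, for $1\le k\le K$. This leaves pieces $P_0,\ldots,P_K$, where $P_k$ contains $S_{2k+1}$, and where $b_k\in P_{k-1}$ and $b_k'\in P_k$. Proposition~\ref{cut-prop} applies to each $S_{2k}$, since the other deleted edges have no endpoint in its body. For every $A\in\mathcal E$, we thus have
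\begin{equation}\label{many}
\sum_{e_1,\ldots,e_K}\ \prod_{k=1}^KQ_{P_{k-1}}(b_k)\,Q_{P_k}(b_k')\ \ge\ \left(\frac{cR^{13}}{\log^{13}n}\right)^K.
\end{equation}

Now sum over $A\in\mathcal E$. The tuple $(A,e_1,\ldots,e_K)$ is determined by the pieces up to translation, the marked cells in them, and the directions of the $K$ deleted edges. Each piece carries at most two marks. By Lemma~\ref{total-lem}, summing over their positions contributes at most~$|P_k|^{12}$.

Suppose that all the pieces that occur satisfy $p(P)\ge\phi(|P|)$, for some positive function~$\phi$. By Proposition~\ref{madras-prop}, at most $C\mu^j/\phi(j)$ of them have size~$j$. Hence
\begin{equation}\label{master}
|\mathcal E|\,\mu^{-n}\le\left(\frac{C\log^{13}n}{R^{13}}\right)^K\sum_{n_0+\cdots+n_K=n}\ \prod_{k=0}^K\frac{n_k^{12}}{\phi(n_k)}.
\end{equation}
The sum has $\binom{n-1}K\le(en/K)^K$ terms. In each of them $\prod_kn_k\le n\,(n/K)^K$, by the inequality of the arithmetic and geometric means.

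\smallskip
\emph{Proof of \eqref{tail}.} We may assume $D\le n$. Let $\mathcal E$ be the set of animals with $\diam A\ge D$. Suppose that $2K+1\le D$, and put $R=\lfloor D/(2K+1)\rfloor\ge D/(6K)$. In each animal of~$\mathcal E$, take a skeleton path along which some coordinate increases by at least~$D$. Let $S_j$ end when that coordinate has first increased by~$jR$. Every piece then has diameter at least~$R$, so \eqref{proj} allows the choice $\phi=R$. Inequality~\eqref{master} becomes
\[
|\mathcal E|\,\mu^{-n}\le n^{12}\left(\frac{C(n/K)^{13}\log^{13}n}{R^{14}}\right)^K\le n^{12}\left(\frac{C_1K(n\log n)^{13}}{D^{14}}\right)^K,
\]
for a constant~$C_1$. Choose
\[
K=\left\lfloor\frac{D^{14}}{eC_1(n\log n)^{13}}\right\rfloor.
\]
Our assumptions on $D$ give $K\ge c\log^{15}n$ and $2K+1\le D$. By~\eqref{quasi},
\[
\Prob_n(\mathcal E)\le n^{12}\exp(C\log^2n-K)\le e^{-K/2}.
\]

\smallskip
\emph{Proof of \eqref{tail2}.} Put $L=n^{1-\rho/13+\eps}$, and let $\mathcal E$ be the set of animals with $\ell(A)\ge L$. Take $K=\lceil n^\eps\rceil$ and $R=\lfloor L/(2K+1)\rfloor$, and choose the subpaths along a longest skeleton path. By~\eqref{proj}, we may use $\phi(j)=j^\rho$. Then \eqref{master} gives
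\[
|\mathcal E|\,\mu^{-n}\le n^{12}\left(\frac{C(n/K)^{13-\rho}\log^{13}n}{(L/K)^{13}}\right)^K=n^{12}\left(CK^\rho n^{-13\eps}\log^{13}n\right)^K\le n^{12}e^{-2K}.
\]
Another use of~\eqref{quasi} concludes the proof.
\end{proof}

\subsection{The upper bound on the counts.}
When the sizes of two joined animals are allowed to vary, the junction must be found among the edges of a core. Madras's exponent corresponds to bounding the number of these edges by the size. Theorem~\ref{diam-thm} shows that there are far fewer. The general plan of improving a joining bound by limiting the possible junctions is that of Hammond's work on polygons counted by perimeter~\cite{Hammond18}.

\begin{proof}[Proof (Theorem~\ref{count-thm}, part $(i)$)]
Set
\[
W(m):=\sum_{m\le n+11\le2m}u_n,\qquad \gamma:=1-\frac{14\rho}{13}+\eps.
\]
It suffices to show that $Y(m):=m^{-\gamma}W(m)$ is bounded.

Let $m$ be large, and let $A,B$ be animals counted by $W(m)$. By~\eqref{proj}, Lemma~\ref{join-lem} joins them in at least $cm^\rho$ ways. Each resulting animal $J$ is counted by $W(2m)$, because
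\[
|J|+11=(|A|+11)+(|B|+11).
\]
The marked edge lies in the $\frac18$-core of~$J$, which has at most $8\ell(J)$ edges by~$(\bf C_2)$. Therefore
\[
m^\rho\,W(m)^2\le C\sum_{2m\le|J|+11\le4m}\ell(J)\,\mu^{-|J|}\le Cm^{1-\rho/13+\eps}\,W(2m)+Cm^2e^{-m^\eps},
\]
where the last step uses~\eqref{tail2} and $u_n\le1$. Hence there is a constant $C_2\ge1$ such that
\[
Y(m)^2\le C_2Y(2m)+1
\]
for all large~$m$. If $Y(m)\ge4C_2$ for one such~$m$, induction gives $Y(2^km)\ge2C_2\cdot2^{2^k}$ for all $k\ge0$. This contradicts the bound $W(2^km)\le2^{k+1}m$.
\end{proof}

\subsection{The lower bound on the counts.}
By Lemma~\ref{crit-lem}, we need an economical way to split an animal. There are two cases. If the core is short, the two pieces lie close together and their relative position is cheap to record. If it is long, Proposition~\ref{cut-prop} applies.

\begin{prop}\label{split-prop}
Let $\eps>0$. For polygons and planar polyominoes, inequality~\eqref{split} holds for all large $n$ with $\gamma=6/7+4\eps$ and some $\delta>0$. For polycubes in~$\Z^3$, it holds with $\gamma=4/3+4\eps$.
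\end{prop}

\begin{proof}
Put $\eta_k=2^{-k}/(4d)$ and $\delta=\eta_{\lfloor1/\eps\rfloor}$, and let
\[
\Sigma:=\sum_{\delta n\le j\le(1-\delta)n}a_ja_{n-j}.
\]
For an animal $A$ of size~$n$, let $r_k$ be the number of edges of its $\eta_k$-core. We have $1\le r_0\le r_1\le\cdots<n$, so there is a least $k\le1/\eps$ with $r_{k+1}\le n^\eps r_k$. For this~$k$, write $r(A)=r_k$, and call the edges of the $\eta_k$-core \emph{admissible}. Deleting an admissible edge, oriented in the positive coordinate direction, produces an ordered pair $(P,P')$ counted by~$\Sigma$.

\smallskip
\emph{Short cores.} Consider an edge on the skeleton path from the deleted edge to the centroid of~$P$. One of its sides contains at least half of~$P$, and the other contains~$P'$. It therefore belongs to the $\eta_{k+1}$-core. The same holds with $P$ and $P'$ exchanged, so the two centroids are at distance at most $r_{k+1}\le n^\eps r(A)$.

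The pair $(P,P')$ and the vector between the centroids determine $A$ and the deleted edge. An animal with $s\le r(A)<2s$ has at least $s$ admissible edges, so there are at most $C(n^\eps s)^d\,\Sigma/s$ such animals. Summing over dyadic values gives, for $s\ge1$,
\begin{equation}\label{short}
\#\{A:\ r(A)\le s\}\le Cn^{d\eps}s^{d-1}\,\Sigma.
\end{equation}

\smallskip
\emph{Long cores.} If $r(A)>s$, then $(\bf C_2)$ provides a path of at least $\delta s$ admissible edges. Sum $Q_P(a)Q_{P'}(a')$ over the edges $aa'$ of this path, and then over all such~$A$. Proposition~\ref{cut-prop} bounds the contribution of each animal from below by $c(s/\log n)^{13}$. Lemma~\ref{total-lem} bounds the total from above by $2dn^{12}\,\Sigma$. Hence
\begin{equation}\label{long}
\#\{A:\ r(A)>s\}\le\frac{Cn^{12}\log^{13}n}{s^{13}}\,\Sigma.
\end{equation}
A plain count of admissible edges, without weights, gives the alternative bound $2dn^2\,\Sigma/s$.

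For $d=2$, take $s=n^{6/7}$ in \eqref{short} and~\eqref{long}; then $n^{12}/s^{13}=n^{6/7}$. For $d=3$, take $s=n^{2/3}$ in~\eqref{short} and in the alternative bound; then $s^2=n^2/s=n^{4/3}$. In both cases $a_n\le n^\gamma\,\Sigma$ for large~$n$, which is~\eqref{split}.
\end{proof}

Since $\eps$ is arbitrary, Proposition~\ref{split-prop} and Lemma~\ref{crit-lem} give part~$(ii)$ of Theorem~\ref{count-thm}. \qed

\section{\bf Conclusions}\label{conclu-sec}

\emph{Critical exponents.}
The table below compares the predicted exponents with the ranges that Theorems~\ref{diam-thm} and~\ref{count-thm} impose, together with the trivial bound $\nu\ge1/d$. The ranges apply whenever the exponents exist.
\begin{equation}\label{final-tab}
\hbox{\small
\begin{tabular}{lll}
\hline\hline
\em Family & \em Predicted \cite{HsNaGr05,PaSo81} & \em Proved\\
\hline
polygons, polyominoes ($d=2$) & $\beta=-1$ & $-13/7\le\beta\le-7/13$\\
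 & $\nu\approx0.641$ & $1/2\le\nu\le13/14$\\
polycubes ($d=3$) & $\beta=-3/2$ & $-7/3\le\beta\le-28/39$\\
 & $\nu=1/2$ & $1/3\le\nu\le13/14$\\
\hline\hline
\end{tabular}}
\end{equation}
In particular, the mean-field value $\beta=-5/2$ is excluded in both dimensions.

The estimates of Theorem~\ref{count-thm} are sums over a range of sizes, so they leave room for oscillations like those of~\cite{BeFlGu11}. A polynomial lower bound on $a_n\mu^{-n}$ for every single $n$ is not obtained here. Neither is the strict inequality $\nu>1/2$ in the plane.

\smallskip
\emph{Methodology.}
Beyond~\eqref{super}, the proof of Theorem~\ref{diam-thm} uses two properties of a family: pieces of animals are animals (Lemma~\ref{piece-lem}), and two animals can be joined from the side at any offset (Lemma~\ref{join-lem}). The second property is where branching enters, and it has no counterpart for self-avoiding walks. The method should therefore extend to other families of branched objects and to other lattices.

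Proposition~\ref{cut-prop} concerns abstract trees and uses no geometry. It resembles the principle that porous sets have small dimension~\cite{KoRo97}, with side branches in the role of the holes. All our exponents derive from the power $12$ in~\eqref{defQ}, and we do not expect them to be optimal. A tip weight with total at most $|P|^{q/2}$ that gains a factor $r^{q+1}$ in~\eqref{gain} would give $\nu\le(q+1)/(q+2)$, and would improve both bounds on $\beta$ as soon as $q<12$.

\end{document}
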